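\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[authoryear,round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bP{\mathbb P}\def\bE{\mathbb E}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cS{\mathcal S}\def\cE{\mathcal E}
\def\eps{\varepsilon}\def\ii{\mathrm i}\def\Sine{\mathrm{Sine}}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}

\title{High-dimensional limits of local eigenvalue statistics for general Wishart and matrix It\^o processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove bulk universality for It\^o processes with values in real symmetric or complex Hermitian matrices. The drift and the covariance are arbitrary adapted processes, assumed only to be bounded and H\"older continuous in time, with noise that is non-degenerate near the energy considered. At every positive time we obtain a local law down to the scale $N^{-1+\eps}$, a H\"older density for every limit measure, delocalization of the eigenvectors, and convergence to the sine process at every fixed energy of positive density. The results cover generalized Wishart processes with H\"older coefficients, the related particle systems, and Wishart processes with matrix parameters. Universality fails if the regularity in time or the non-degeneracy is dropped.
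\end{abstract}

\section{Introduction}\label{sec:intro}

The spectrum of an $N\times N$ matrix diffusion can be observed on two scales. On the global scale one sees the empirical measure, and on the local scale $1/N$ one sees individual eigenvalues. This paper is about the local scale. We write $\cH_N$ for the space of $N\times N$ real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) matrices. Real functions act on $\cH_N$ by the spectral calculus.

The basic model is the \emph{generalized Wishart process}
\begin{equation}\label{eq:gw}
dX_t=g_N(X_t)\,dB_t\,h_N(X_t)+h_N(X_t)\,dB_t^{\intercal}g_N(X_t)+b_N(X_t)\,dt,
\end{equation}
driven by a matrix $B$ of independent real Brownian motions. Put $G_N(x,y)=g_N^2(x)h_N^2(y)+g_N^2(y)h_N^2(x)$. By \citet{GM13}, until they collide the eigenvalues solve
\begin{equation}\label{eq:ev}
d\lambda_i=2g_N(\lambda_i)h_N(\lambda_i)\,dW_i+\Big(b_N(\lambda_i)+\sum_{j\ne i}\frac{G_N(\lambda_i,\lambda_j)}{\lambda_i-\lambda_j}\Big)dt .
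\end{equation}
Two choices of coefficients are classical.
\begin{itemize}
\item Constant $g_N,h_N$ and $b_N=0$ give the Brownian motion of \citet{Dyson}.
\item The choice $g_N(x)=\sqrt x$ with constant $h_N,b_N$ gives the Wishart process of \citet{Bru}.
\end{itemize}
Models used in practice often have less symmetry than \eqref{eq:gw}. Multivariate volatility, for instance, is described in \citet{DGT} by a Wishart process with matrix parameters $Q,F,\Phi$,
\begin{equation}\label{eq:bru}
dX_t=N^{-1/2}\big(\sqrt{X_t}\,dB_t\,Q+Q^\intercal dB_t^\intercal\sqrt{X_t}\big)+(\Phi+FX_t+X_tF^\intercal)\,dt .
\end{equation}
In general its eigenvalues satisfy no closed equation.

On the global scale, the two classical cases were treated by \citet{RS} and \citet{CG}. For general coefficients, \citet{SYY20} and \citet{MP} proved that the empirical measures are relatively compact and derived an equation for their limit points. \citet{BLL} study equations of this type through viscosity solutions and obtain a bounded density for a class of smooth kernels. See \citet{SYY22} for a survey.

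On the local scale, the Wigner--Dyson--Mehta prediction is that the bulk statistics depend only on $\beta$. For Dyson's Brownian motion with general initial data this was proved at fixed energy by \citet{LSY}. \citet{HL} obtained a local law and gap universality when a smooth potential is added. Universality is also known for matrices with decaying correlations \citep{EKS}, for perturbative several-matrix models \citep{FG} and, very recently, for noncomposite polynomials of Wigner matrices \citep{GHW}. These proofs start from an explicit law or from a self-consistent equation for the resolvent. We know of no local result for \eqref{eq:gw} with general $g_N,h_N$, even smooth ones. There the limit equation is not closed in the Stieltjes transform, and it can have several solutions \citep{MP}.

We show that the prediction holds for every matrix It\^o process whose coefficients are bounded, H\"older continuous in time, and non-degenerate near the energy considered (Theorems~\ref{thm:local} and~\ref{thm:univ}). No invariance, Markov property or independence of entries is assumed, and no equation for the limit measure is used. For \eqref{eq:gw} with H\"older coefficients of linear growth and bounded initial data, this gives sine statistics at every positive time and every energy $E$ at which the limit density and $\liminf NG_N(E,E)$ are positive.

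The proof rests on two constructions. First, we add to $X_T$ a conditionally Gaussian matrix of variance $O(t^{1+\alpha})$, where $\alpha$ is the H\"older exponent, so that the sum contains an independent GOE or GUE component of variance of order $t$. At spectral scales between $t^{1+\alpha}$ and $t$ the added matrix is invisible, while the component smooths the spectrum. Repeating this on all dyadic scales gives the local law, and one more application reduces universality to the theorem of \citet{LSY}. Second, noise that is missing away from $E$ is supplied by a random congruence $X-E\mapsto S^*(X-E)S$, which hardly moves the eigenvalues near $E$.

Several ingredients are borrowed. Completing a martingale to a Gaussian vector is an argument of Maurey, used in \citet{EL}. Freezing the coefficients to prove regularity of a density is the method of \citet{FP} and \citet{DR}. Lemma~\ref{lem:char} follows the method of characteristics of \citet{HL} and \citet{vSW}, and Lemma~\ref{lem:free} is a scale-invariant form of an estimate of \citet{Biane}.

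Section~\ref{sec:main} gives the conditions and the main theorems. Section~\ref{sec:wishart} applies them to \eqref{eq:gw}, to particle systems and to \eqref{eq:bru}. The theorems are proved for uniformly elliptic processes in Section~\ref{sec:elliptic} and in general in Section~\ref{sec:general}. Section~\ref{sec:disc} discusses the conditions.

\section{Local limits of eigenvalues for matrix It\^o processes}\label{sec:main}

We denote the operator norm by $\|\cdot\|$ and the Hilbert--Schmidt norm by $\|\cdot\|_2$, and put $\tr=N^{-1}\Tr$. The space $\cH_N$ is Euclidean with inner product $(A,A')=\Tr AA'$. Let $a$ be a nonnegative symmetric operator on it. A centered Gaussian matrix $W\in\cH_N$ has \emph{covariance} $a$ if $\bE(A,W)^2=\frac2{\beta N}(A,aA)$ for all $A\in\cH_N$. When $a$ is the identity we call $W$ \emph{standard}; this is the GOE or GUE with limiting spectrum $[-2,2]$. If $a\le\tau$, then
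\begin{equation}\label{eq:var}
\bE|\Tr AW|^2\le 2\tau N^{-1}\|A\|_2^2\qquad\text{for every complex matrix }A .
\end{equation}

For each $N$, consider an $\cH_N$-valued It\^o process on a filtered probability space satisfying the usual conditions,
\begin{equation}\label{eq:ito}
X_t=X_0+\int_0^tD_s\,ds+M_t,\qquad d\big\langle (A,M)\big\rangle_t=\frac{2}{\beta N}(A,a_tA)\,dt\quad(A\in\cH_N).
\end{equation}
Here $M$ is a continuous local martingale with $M_0=0$, and the drift $D$ and the covariance $a$ are continuous and adapted. Fix $T>0$, $\alpha\in(0,1]$ and $E_0\in\bR$. For $K\ge1$, let $\Omega_N(K)$ be the event on which the following conditions hold.
\begin{itemize}
\item[(A)] $\|X_t\|+\|D_t\|+\|a_t\|\le K$ for $t\in[0,T]$.
\item[(B)] $\|D_t-D_s\|+\|a_t-a_s\|\le K|t-s|^\alpha$ for $s,t\in[0,T]$.
\item[(C)] $(A,a_TA)+\|(X_T-E_0)A\|_2^2\ge K^{-1}\|A\|_2^2$ for $A\in\cH_N$.
\end{itemize}

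\begin{remark}
Condition (C) asks for noise only on the spectral subspace of $X_T$ near $E_0$. It holds for every $E_0$ if $a_T\ge K^{-1}$. Since the process can be restarted, it is enough to have (A) and (B) on a fixed interval $[T_0,T]$.
\end{remark}

Let $\lambda_1\le\dots\le\lambda_N$ be the eigenvalues of $X_T$, with orthonormal eigenvectors $u_i$. Define the empirical measure and its density on the scale $\eta$ by
\[
L_N=\frac1N\sum_{i=1}^N\delta_{\lambda_i},\qquad \rho_N(E,\eta)=\frac1\pi\int\frac{\eta\,L_N(dx)}{(x-E)^2+\eta^2},\qquad \rho_N(E)=\rho_N(E,N^{-1/2}).
\]
A statement holds \emph{with overwhelming probability} (w.o.p.) \emph{on} an event $\Omega$ if, for each $p$, the probability that $\Omega$ occurs and the statement fails is at most $N^{-p}$ for $N\ge N_0$. The threshold $N_0$ depends only on $p$ and the fixed parameters, so polynomially many such statements hold simultaneously.

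\begin{theorem}\label{thm:local}
Let $K\ge1$, $\gamma=\min(\alpha,1/3)/48$ and $J=\{E:|E-E_0|\le(4K)^{-1/2}\}$. There is a constant $C$ such that, for every $\eps\in(0,1/2)$, the following hold w.o.p.\ on $\Omega_N(K)$.

(i) For all $E,E'\in J$ and $\eta,\eta'\ge N^{-1+\eps}$,
\begin{equation}\label{eq:local}
\rho_N(E,\eta)\le C,\qquad |\rho_N(E,\eta)-\rho_N(E',\eta')|\le C\big(|E-E'|+\eta+\eta'\big)^\gamma+CN^{-\eps/8}.
\end{equation}

(ii) Given a constant $\varrho>0$ and a deterministic unit vector $q$, we have $|q^*u_i|^2\le N^{-1+\eps}$ for all $i$ such that $\lambda_i\in J$ and $\rho_N(\lambda_i)\ge\varrho$.
\end{theorem}

Let $\Sine_\beta$ be the bulk limit of the GOE or GUE eigenvalues, scaled to intensity one. Its Laplace functional at intensity $\varrho$ is
\[
\cL(f,\varrho)=\bE\exp\Big(-\sum_{\xi\in\Sine_\beta}f(\xi/\varrho)\Big).
\]

\begin{theorem}\label{thm:univ}
Assume that
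\begin{equation}\label{eq:tight}
\lim_{K\to\infty}\liminf_{N\to\infty}\bP(\Omega_N(K))=1 .
\end{equation}
Then for every nonnegative $f\in C_c(\bR)$ and every $\psi\in C_c((0,\infty))$,
\begin{equation}\label{eq:univ}
\lim_{N\to\infty}\bE\Big[\psi(\rho_N(E_0))\Big(e^{-\sum_if(N(\lambda_i-E_0))}-\cL(f,\rho_N(E_0))\Big)\Big]=0 .
\end{equation}
\end{theorem}

Neither theorem requires $L_N$ to converge. When it does, they take a familiar form.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:tight}, and let $L_N\to\mu$ in law along a subsequence. Then almost surely $\mu$ has a $\gamma$-H\"older density $\rho$ in a neighborhood of $E_0$. If $\mu$ is deterministic, then along this subsequence $\rho_N(E_0,\eta_N)\to\rho(E_0)$ in probability whenever $N^{-1+\eps}\le\eta_N\to0$. If in addition $\rho(E_0)>0$, then
\[
\sum_{i=1}^N\delta_{N\rho(E_0)(\lambda_i-E_0)}\longrightarrow\Sine_\beta\qquad\text{in law.}
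\]
\end{corollary}

\begin{proof}
Fix $K$ and $n$. The measures that satisfy \eqref{eq:local} for $\eta,\eta'\ge1/n$, with $1/n$ in place of $CN^{-\eps/8}$, form a weakly closed set. These sets decrease with $n$. Hence $\mu$ lies in all of them with probability at least $\liminf_N\bP(\Omega_N(K))$. On that event the Poisson integral of $\mu$ converges uniformly on $J$ to a $\gamma$-H\"older function, which is the density of $\mu$ in the interior of $J$. Letting $K\to\infty$ gives the first claim.

For the second, use \eqref{eq:local} with $\eta=\eta_N$ and $\eta'$ fixed, and let $N\to\infty$, then $\eta'\to0$, then $K\to\infty$. The third follows from \eqref{eq:univ} with $\psi(\rho(E_0))=1$.
\end{proof}

We shall use the following standard estimate several times.

\begin{lemma}\label{lem:path}
W.o.p.\ on the event $\{\sup_{t\le T}(\|D_t\|+\|a_t\|)\le K\}$, we have $\|X_t-X_s\|\le C|t-s|^{1/3}$ for all $s,t\in[0,T]$. The same holds for a matrix $\Gamma_t$ of independent real or complex Brownian motions of variance $t/N$. A centered Gaussian matrix with covariance at most $1$ has norm at most $C$ w.o.p.
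\end{lemma}

\begin{proof}
Stop $M$ when $\|a_t\|$ exceeds $K$. For unit vectors $p,p'$, the brackets of the real and imaginary parts of $p^*M_tp'$ grow at rate at most $2K/N$. The exponential martingale inequality and a union bound over $1/4$-nets of the sphere give
\[
\bP\big(\|M_t-M_s\|>x\sqrt{t-s}\big)\le C^Ne^{-cNx^2}.
\]
Apply this to the dyadic intervals of generation $j$ with $x=C_12^{j/6}$ and $C_1$ large, and sum along dyadic expansions. The same argument applies to $\Gamma$. The last claim is the case of constant covariance.
\end{proof}

\section{Local limits for Wishart processes and particle systems}\label{sec:wishart}

For \eqref{eq:gw} we impose the following conditions, with constants $C_0$ and $\alpha_0\in(0,1]$.
\begin{itemize}
\item[(A')] $\|X_0\|\le C_0$, $\ |b_N(x)|\le C_0(1+|x|)$ and $NG_N(x,y)\le C_0(1+|x|)(1+|y|)$.
\item[(B')] The functions $b_N$ and $NG_N$ are $\alpha_0$-H\"older on compact sets, uniformly in $N$.
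\item[(C')] $\liminf_NNG_N(E_0,E_0)>0$.
\end{itemize}

\begin{remark}
The Lipschitz hypotheses of Corollaries 2.1 and 2.2 of \citet{SYY20} imply (B') and the growth bounds in (A'). We need neither pathwise uniqueness nor the absence of collisions for \eqref{eq:gw}.
\end{remark}

\begin{theorem}\label{thm:gw}
Under (A'), (B') and (C'), any sequence of weak solutions of \eqref{eq:gw} satisfies \eqref{eq:tight} for every $T>0$, with $\beta=1$ and $\alpha=\alpha_0/12$. Hence Theorems~\ref{thm:local} and~\ref{thm:univ} and Corollary~\ref{cor:main} apply.
\end{theorem}

The proof needs a bound on the norm of $X_t$. In this section $\lambda_i$ denotes the eigenvalues of $X_t$, and matrix entries are taken in an eigenbasis of $X_t$.

\begin{lemma}\label{lem:norm}
Let $X$ be as in \eqref{eq:ito} with $\|X_0\|\le C_0$. Suppose that at all times
\[
|(D_t)_{ii}|\le C_0(1+|\lambda_i|),\qquad (A,a_tA)\le C_0\sum_{i,j}(1+|\lambda_i|)(1+|\lambda_j|)|A_{ij}|^2 .
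\]
Then the random variables $\sup_{t\le T}\|X_t\|$, $N\ge1$, are tight.
\end{lemma}

\begin{proof}
Let $R=R_0e^{ct}$ with $R_0\ge2(C_0+1)$. For $|x|<R$ put
\[
\varphi(x)=\frac{1+x^2}{R^2-x^2},\qquad \chi(x)=\frac{R^2}{R^2-x^2}\le1+\varphi(x),\qquad k(x)=\frac{(1+x^2)\chi(x)^2}{R^2}.
\]
Then $\partial_t\varphi=-2ck$ and $(1+|x|)|\varphi'(x)|\le8k(x)$. From $\varphi=\frac{R^2+1}{2R}\big(\frac1{R-x}+\frac1{R+x}\big)-1$ and $(R\pm x)^{-1}\le2\chi(x)/R$ we get
\[
0\le\frac{\varphi'(x)-\varphi'(y)}{x-y}\le\frac{16}{R^2}\chi(x)\chi(y)\big(\chi(x)+\chi(y)\big).
\]
For $|y|\le|x|$, the product of the right side with $(1+|x|)(1+|y|)$ is at most $64k(x)\chi(y)$.

The Hessian of $\Tr\varphi(X)$ is the quadratic form $\sum_{i,j}\frac{\varphi'(\lambda_i)-\varphi'(\lambda_j)}{\lambda_i-\lambda_j}|A_{ij}|^2$. By It\^o's formula, the drift of $y_t=\tr\varphi(X_t)$ is therefore at most $(-2c+C(1+y_t))\tr k(X_t)$, where $C$ depends only on $C_0$. Take $c=C$. Then $y$, stopped when it reaches $1$, is a nonnegative supermartingale. It must reach $1$ before $\|X_t\|$ reaches $R$. Hence
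\[
\bP\Big(\sup_{t\le T}\|X_t\|\ge R_0e^{cT}\Big)\le\frac{1+C_0^2}{R_0^2-C_0^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gw}]
The bracket of $(A,M)$ grows at rate $4\|g_N(X_t)Ah_N(X_t)\|_2^2$, so
\begin{equation}\label{eq:schur}
D_t=b_N(X_t),\qquad (A,a_tA)=\sum_{i,j}NG_N(\lambda_i,\lambda_j)|A_{ij}|^2 .
\end{equation}
By Lemma~\ref{lem:norm} we may work on the event $\sup_t\|X_t\|\le R$, with $R$ fixed. There (A) holds for a suitable $K$.

For a function $F$ on $\bR^2$, let $F[X]$ be the operator that multiplies $A_{ij}$ by $F(\lambda_i,\lambda_j)$. Its norm is at most $\sup|F|$. For $F=e^{\ii(\xi x+\xi'y)}$ it is $A\mapsto e^{\ii\xi X}Ae^{\ii\xi'X}$, which is Lipschitz in $X$ with constant $|\xi|+|\xi'|$. Let $F$ be $NG_N$ times a smooth cutoff equal to one on $[-R,R]^2$, and let $F_r$ be its mollification on the scale $r\le1$. Then $|F-F_r|\le Cr^{\alpha_0}$ and $\int(|\xi|+|\xi'|)|\widehat F_r|\le Cr^{-3}$. Thus
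\[
\|F[X]-F[Y]\|\le Cr^{\alpha_0}+Cr^{-3}\|X-Y\| .
\]
The choice $r=\min(1,\|X-Y\|^{1/4})$ shows that $F[X]$ is $\alpha_0/4$-H\"older in $X$ on bounded sets. The same argument applies to $b_N(X)$, and Lemma~\ref{lem:path} gives (B).

Finally, the left side of (C) equals
\[
\sum_{i,j}\Big(NG_N(\lambda_i,\lambda_j)+\tfrac12(\lambda_i-E_0)^2+\tfrac12(\lambda_j-E_0)^2\Big)|A_{ij}|^2 .
\]
By (B') and (C'), the weights are bounded below by a positive constant for large $N$.
\end{proof}

\textbf{Particle systems.} Let $H_N\ge0$ be symmetric, and let $\sigma_N,b_N,H_N$ be continuous. Following \citet{GM14}, consider
\begin{equation}\label{eq:particle}
dx_i=\sigma_N(x_i)\,dW_i+\Big(b_N(x_i)+\sum_{j\ne i}\frac{H_N(x_i,x_j)}{x_i-x_j}\Big)dt,\qquad 1\le i\le N .
\end{equation}
A solution that does not collide or explode on $[0,T]$ is always the spectrum of a matrix It\^o process. To see this, take an independent standard Brownian motion $Z$ in $\cH_N$. Define a skew-adjoint local martingale $P$ with zero diagonal by
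\[
dP_{ij}=\frac{\sqrt{NH_N(x_i,x_j)}}{x_j-x_i}\,dZ_{ij}.
\]
The solution of $dU=U(dP+\frac12dP\,dP)$, $U_0=I$, is orthogonal or unitary. With $\mathbf x=\operatorname{diag}(x_i)$ and $X=U\mathbf xU^*$, It\^o's formula gives
\[
U^*\,dX\,U=d\mathbf x+[dP,\mathbf x]+\tfrac12[dP,[dP,\mathbf x]].
\]
The last term is diagonal and cancels the singular drift in \eqref{eq:particle}. Hence
\begin{equation}\label{eq:lift}
D_t=b_N(X_t),\qquad (A,a_tA)=\frac{\beta N}2\sum_i\sigma_N^2(x_i)A_{ii}^2+\sum_{i\ne j}NH_N(x_i,x_j)|A_{ij}|^2 .
\end{equation}
The proof of Theorem~\ref{thm:gw} used only the form \eqref{eq:schur} of the coefficients, so we obtain the following.

\begin{corollary}
Suppose that $\beta\sigma_N^2(x)=2H_N(x,x)$ with $\beta\in\{1,2\}$, and that (A'), (B'), (C') hold with $H_N$ in place of $G_N$. Then Theorem~\ref{thm:local}(i), Theorem~\ref{thm:univ} and Corollary~\ref{cor:main} apply to any non-colliding, non-exploding solutions of \eqref{eq:particle}.
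\end{corollary}

\textbf{Wishart processes with matrix parameters.} In \eqref{eq:bru} the matrices $Q,F,\Phi$ need not commute with each other or with $X_0$.

\begin{corollary}
Let $X$ be positive semidefinite weak solutions of \eqref{eq:bru}, with $X_0,Q,Q^{-1},F,\Phi$ bounded in norm uniformly in $N$. Then \eqref{eq:tight} holds with $\beta=1$ and $\alpha=1/3$, for every $T>0$ and every $E_0>0$.
\end{corollary}

\begin{proof}
Here $(A,a_tA)=2\Tr(Q^\intercal QAX_tA)$ and $(D_t)_{ii}=\Phi_{ii}+2\lambda_iF_{ii}$. Lemma~\ref{lem:norm} gives (A). Both $a_t$ and $D_t$ are affine in $X_t$, so Lemma~\ref{lem:path} gives (B). The left side of (C) is at least $\Tr\big(A(cX_T+(X_T-E_0)^2)A\big)$ with $c>0$, and $cx+(x-E_0)^2$ has a positive minimum on $[0,\infty)$.
\end{proof}

\section{Local limits for uniformly elliptic processes}\label{sec:elliptic}

In this section $T=1$, and $K\ge1$ and $\kappa,\alpha\in(0,1]$ are fixed. Let $\Xi$ be the event on which (B) holds, $\|X_1\|\le N$, and $a_s\ge\kappa$ for all $s\in[0,1]$. The letter $Z$ denotes a standard Gaussian matrix, and $q$ is a deterministic unit vector.

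For $Y\in\cH_N$ and $z$ in the upper half-plane $\bC_+$, put
\[
m_Y(z)=\tr(Y-z)^{-1},\qquad v_Y(z)=\im m_Y(z),\qquad w_Y(z)=\im q^*(Y-z)^{-1}q .
\]
The resolvent $G=(Y-z)^{-1}$ satisfies
\begin{equation}\label{eq:ward}
\tr|G|^2=v_Y(z)/\im z,\qquad \|Gq\|^2=\|G^*q\|^2=w_Y(z)/\im z .
\end{equation}
Let $m_{Y,t}(z)$ be the unique solution in $\bC_+$ of $m=m_Y(z+tm)$, and put $v_{Y,t}=\im m_{Y,t}$. The function $m_{Y,t}$ is the Stieltjes transform of the free convolution of the empirical measure of $Y$ with the semicircle law of variance $t$ \citep{Biane}.

Let $v$ be the imaginary part of the Stieltjes transform of a probability measure $\nu$. Then $\eta v(E+\ii\eta)$ is nondecreasing in $\eta$. If $v\le\Lambda$ on the line $\im z=\eta$, then every interval of length $2\eta$ has mass at most $2\Lambda\eta$. For $\Lambda\ge1$ and $\eta\le1/2$ it follows that
\begin{equation}\label{eq:log}
\int\frac{\nu(dx)}{|x-z|}\le C\Lambda|\log\eta|,\qquad \im z\ge\eta .
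\end{equation}

The first lemma is the only place in this section where the dynamics enter.

\begin{lemma}\label{lem:complete}
Let $t\in(0,1]$ and $\tau=2Kt^{1+\alpha}$. On an extension of the probability space there are $\cH_N$-valued random matrices $W,R,V,Z$ with the following properties. The matrix $Z$ is standard and independent of $V$. Given $\mathcal F_1$, the matrix $W$ is centered Gaussian. On $\Xi$ its conditional covariance is at most $\tau$, $\|R\|\le\tau$, and
\begin{equation}\label{eq:complete}
X_1+W+R=V+\sqrt{\kappa t}\,Z .
\end{equation}
\end{lemma}

\begin{proof}
Let $t_0=1-t$ and $\sigma=\inf\{s\ge t_0:\|a_s-a_{t_0}\|>Kt^\alpha\}\wedge1$. Define
\[
\Sigma=t\big(a_{t_0}+Kt^\alpha+\kappa\mathbf 1_{\{a_{t_0}\not\ge\kappa\}}\big),\qquad \Delta=\Sigma-\int_{t_0}^\sigma a_s\,ds .
\]
Then $\Sigma$ is $\mathcal F_{t_0}$-measurable, $\Sigma\ge\kappa t$ and $\Delta\ge0$. On $\Xi$ we have $\sigma=1$ and $\Delta\le\tau$.

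Given $\mathcal F_1$, let $W$ be centered Gaussian with covariance $\Delta$, and put $U=M_\sigma-M_{t_0}+W$. For $A\in\cH_N$,
\[
\bE\big[e^{\ii(A,U)}\,\big|\,\mathcal F_1\big]=e^{-\frac{(A,\Sigma A)}{\beta N}}\exp\Big(\ii(A,M_\sigma-M_{t_0})+\frac1{\beta N}\int_{t_0}^\sigma(A,a_sA)\,ds\Big).
\]
The last factor is the terminal value of an exponential local martingale that is bounded by an $\mathcal F_{t_0}$-measurable variable. Its conditional mean given $\mathcal F_{t_0}$ is therefore one. So, given $\mathcal F_{t_0}$, the matrix $U$ is Gaussian with covariance $\Sigma$.

On a further extension we can write $U=U'+\sqrt{\kappa t}\,Z$, where $U'$ has conditional covariance $\Sigma-\kappa t$ and $Z$ is standard and independent of $(\mathcal F_{t_0},U')$. Take $V=X_{t_0}+tD_{t_0}+U'$ and $R=\int_{t_0}^1(D_{t_0}-D_s)\,ds$.
\end{proof}

The next lemma controls the left side of \eqref{eq:complete}. The two after it control the right side.

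\begin{lemma}\label{lem:perturb}
There are absolute constants $c_0,C>0$ with the following property. Fix $\eps>0$. Let $Y\in\cH_N$ be deterministic with $\|Y\|\le N$. Suppose that $v_Y\le\Lambda$ on $\{\im z\ge\eta\}$, where $\Lambda\ge1$ and $N^{-2}\le\eta\le1/2$. Let $W$ be centered Gaussian with covariance at most $\tau$. Put
\[
\delta=\frac{\tau\Lambda|\log\eta|}{\eta},\qquad \cE=\Lambda\delta+\frac{N^\eps\sqrt\delta}{N\eta}+\frac1N,
\]
and assume $\cE\le c_0\Lambda$. Then w.o.p., for all $R\in\cH_N$ with $\|R\|\le\tau$,
\begin{equation}\label{eq:perturb}
\sup_{\im z\ge\eta}|m_{Y+W+R}(z)-m_Y(z)|\le C\cE .
\end{equation}
If $\eta\ge1/N$, then for each $z$ with $\im z\ge\eta$ we also have w.o.p., for all such $R$,
\begin{equation}\label{eq:perturbw}
|\log w_{Y+W+R}(z)-\log w_Y(z)|\le C\delta+N^\eps(N\eta)^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Note that $\tau/\eta\le2\delta\le2c_0$. Let $(W_s)_{s\le1}$ be a Brownian motion with $W_1=W$, and put $Y_s=Y+W_s$ and $G=(Y_s-z)^{-1}$. It\^o's formula gives
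\begin{equation}\label{eq:dG}
dG=-G\,dW_s\,G+G\,\cS[G]\,G\,ds,\qquad\text{where }\cS[A]=\bE[WAW].
\end{equation}
Expanding $G$ in its eigenvectors and using \eqref{eq:var} with the Cauchy--Schwarz inequality, we get $\|\cS[G]\|\le2\tau\tr|G|$.

Stop the process when $\sup_Ev_{Y_s}(E+\ii\eta)$ reaches $2\Lambda$. Until then, \eqref{eq:log} gives $\|\cS[G]\|\le C\delta\eta$ for $\im z\ge\eta$. Take $\im z=\eta$. By \eqref{eq:ward}, the drift of $\tr G$ is at most $C\Lambda\delta$ in modulus. Its bracket grows at rate at most
\[
2\tau N^{-2}\tr|G|^4\le4\tau\Lambda N^{-2}\eta^{-3}\le C\delta(N\eta)^{-2}.
\]
Hence w.o.p.\ $|m_{Y_s}(z)-m_Y(z)|\le C\cE$ up to the stopping time.

This bound holds simultaneously on the whole line. Indeed, we can use a grid of mesh $N^{-6}$ for $|\re z|\le N^3$, and beyond it both transforms are $O(N^{-3})$ by Lemma~\ref{lem:path}. If $c_0$ is small, the level $2\Lambda$ is therefore never reached. The maximum principle now gives \eqref{eq:perturb} for $R=0$.

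Similarly, $w=w_{Y_s}(z)$ has drift at most $C\delta w$ in modulus, and its bracket grows at rate at most $2\tau N^{-1}\eta^{-2}w^2\le C\delta w^2/(N\eta)$. It\^o's formula for $\log w$ gives \eqref{eq:perturbw} for $R=0$.

Finally, the resolvent identity and \eqref{eq:ward} give, for $\im z\ge\eta$,
\[
|m_{Y_1+R}-m_{Y_1}|\le2\delta\sqrt{v_{Y_1+R}\,v_{Y_1}},\qquad |w_{Y_1+R}-w_{Y_1}|\le2\delta\sqrt{w_{Y_1+R}\,w_{Y_1}} .
\]
So adding $R$ changes $m$ by $O(\Lambda\delta)$ and $\log w$ by $O(\delta)$.
\end{proof}

\begin{lemma}\label{lem:char}
Fix $\eps\in(0,1/2)$ and $\varrho>0$. Let $V\in\cH_N$ be deterministic with $\|V\|\le3N$, let $t\in(0,1]$, and put $Y=V+\sqrt t\,Z$. Then w.o.p.
\begin{equation}\label{eq:char}
|v_Y(z)-v_{V,t}(z)|\le\frac{2N^\eps}{N\im z}\qquad\text{for all $z$ with }\im z\ge1/N .
\end{equation}
For each $z$ with $|z|\le1$, $\im z\ge N^{-1+2\eps}$ and $v_{V,t}(z)\ge\varrho$, we have w.o.p.
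\begin{equation}\label{eq:charw}
\big|\log w_Y(z)-\log w_V\big(z+tm_{V,t}(z)\big)\big|\le N^\eps(N\im z)^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $z=E+\ii\eta$ with $\eta\ge1/N$ and $|z|\le N^4$, and put $\omega=m_{V,t}(z)$.

\textbf{Step 1.} Suppose that $N\eta\im\omega\ge N^\eps/2$. Let $Z_s$ be a standard Brownian motion with $Z_t=\sqrt t\,Z$. Put
\[
z_s=z+(t-s)\omega,\qquad \eta_s=\im z_s,\qquad G=(V+Z_s-z_s)^{-1},\qquad e_s=\tr G-\omega .
\]
Then $e_0=0$. Now $\cS[G]=\tr G+(2-\beta)G/N$, so \eqref{eq:dG} and the motion of $z_s$ give
\begin{equation}\label{eq:dG2}
dG=-G\,dZ_s\,G+e_sG^2\,ds+\frac{2-\beta}NG^3\,ds .
\end{equation}
Stop when $|e_s|=N^{\eps/2}/(N\eta_s)$. Until then $|e_s|\le2N^{-\eps/2}\im\omega$, so that
\[
\tr|G|^2\le(1+2N^{-\eps/2})\im\omega/\eta_s .
\]
We have $\im\omega\,ds=-d\eta_s$ and $\eta_0/\eta\le N^C$. Hence $\exp\int_r^s\tr|G|^2\le2\eta_r/\eta_s$.

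Take the normalized trace of \eqref{eq:dG2}. Up to time $s$, the martingale term has bracket at most $C(N\eta_s)^{-2}$, and the last term contributes at most $C(N\eta_s)^{-1}$. By a union bound over dyadic values of $\eta_s$, w.o.p.\ these two terms together are at most $N^{\eps/4}/(N\eta_s)$ for all $s$. Gronwall's inequality yields
\[
|e_s|\le\frac{N^{\eps/4}}{N\eta_s}+\int_0^s\frac{N^{\eps/4}}{N\eta_r}\,\frac{2\im\omega}{\eta_r}\,\frac{2\eta_r}{\eta_s}\,dr\le\frac{CN^{\eps/4}\log N}{N\eta_s}.
\]
So the process is not stopped, and $|m_Y(z)-\omega|\le N^{\eps/2}/(N\eta)$.

By \eqref{eq:dG2} and \eqref{eq:ward}, the drift of $\log\im q^*Gq$ is at most $CN^{\eps/2}/(N\eta_s^2)$ in modulus, and its bracket grows at rate at most $2/(N\eta_s^2)$. Since $\int_0^t\eta_s^{-2}ds\le(\eta\im\omega)^{-1}$, this proves \eqref{eq:charw}.

\textbf{Step 2.} Suppose that $N\eta\im\omega<N^\eps/2$ and $|z|\le N^3$. There is $\eta'\in(\eta,2N^3)$ with $N\eta'v_{V,t}(E+\ii\eta')=N^\eps/2$. By monotonicity and Step~1,
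\[
N\eta\,v_Y(z)\le N\eta'v_Y(E+\ii\eta')\le N^\eps .
\]
Thus in both cases $|v_Y(z)-v_{V,t}(z)|\le N^\eps/(N\eta)$ w.o.p. A grid of mesh $N^{-7}$ gives \eqref{eq:char} for $|z|\le N^3$. For $|z|>N^3$ both transforms equal $-1/z+O(N|z|^{-2})$, which suffices.
\end{proof}

\begin{lemma}\label{lem:free}
Let $V\in\cH_N$, and write $m_s=m_{V,s}$ and $v_s=v_{V,s}$. Suppose that $v_t\le\Lambda$ on $\{\im z\ge t\Lambda\}$. Then for $s\in[t/2,t]$ and $z,z'\in\bC_+$, with an absolute constant $C$,
\begin{equation}\label{eq:free}
|m_s'(z)|\le\frac{C\Lambda^2}{t\,v_s(z)^2},\qquad |v_s(z)-v_s(z')|\le C\Lambda\Big(\frac{|z-z'|}{t\Lambda}\Big)^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $v_V\le\Lambda$ on $\{\im\zeta\ge2t\Lambda\}$. Move $\zeta$ down a vertical line from infinity, and put $z=\zeta-tm_V(\zeta)$. As long as $\im z\ge t\Lambda$, we have $m_V(\zeta)=m_t(z)$. Then $v_V(\zeta)\le\Lambda$ and $\im z\ge\im\zeta-t\Lambda$. By continuity this persists down to $\im\zeta=2t\Lambda$.

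Let $\nu$ be the empirical measure of $V$. It gives mass at most $4t\Lambda^2$ to every interval of length $4t\Lambda$. Hence, for $L=C_1t\Lambda$ with $C_1$ large,
\begin{equation}\label{eq:tail}
t\int_{|u-x|>L}\frac{\nu(du)}{(u-x)^2}\le\frac14\qquad\text{for all }x\in\bR .
\end{equation}

Now fix $z\in\bC_+$, and put $v=v_s(z)$ and $\zeta=z+sm_s(z)=x+\ii y$. Then $v=v_V(\zeta)$ and $y>sv$. In particular $v\le4\Lambda$, since otherwise $y\ge2t\Lambda$ would force $v\le\Lambda$. Let
\[
I=s\int\frac{\nu(du)}{|u-\zeta|^2}=\frac{sv}y<1 .
\]
We have $m_s'(z)=m_V'(\zeta)/(1-sm_V'(\zeta))$ and $|sm_V'(\zeta)|\le I$, while
\[
\re\big(1-sm_V'(\zeta)\big)=1-I+2s\int\frac{y^2\,\nu(du)}{|u-\zeta|^4}.
\]
If $I\le1/2$, this is at least $1/2$. If $I>1/2$, then $sv<y\le8t\Lambda$, and by \eqref{eq:tail} it is at least $y^2/(2L^2+2y^2)$. In both cases it is at least $cv^2/\Lambda^2$, which gives the first bound. It follows that $|\nabla v_s^3|\le C\Lambda^2/t$. The second bound follows because $|v-v'|^3\le|v^3-v'^3|$ for $v,v'\ge0$.
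\end{proof}

For the rest of the section, $\eta_N\to0$ is a fixed sequence with $\eta_N\ge N^{-1/2}$, and $v=v_{X_1}$, $w=w_{X_1}$.

\begin{proposition}\label{prop:local}
There is $C=C(K,\kappa,\alpha)$ such that, for every $\eps\in(0,1/2)$ and $\varrho>0$, the following hold w.o.p.\ on $\Xi$.

(i) We have $v\le C$ on $\{\im z\ge N^{-1+\eps}\}$. If $\im z,\im z'\in[N^{-1+\eps},r]$ and $|\re(z-z')|\le2r$, then
\[
|v(z)-v(z')|\le C\big(r^{\alpha/12}+N^{-\eps/2}\big).
\]

(ii) If $v(\ii\eta_N)\ge\varrho$, then $w(\ii\eta)\le C_\varrho$ for all $\eta\ge N^{-1+\eps}$.
\end{proposition}

\begin{proof}
Let $h_0$ be a small constant, and put $\Lambda=2/h_0$ and $h_j=2^{-j}h_0$. In Step~1 the constants $C,C_1$ do not depend on $h_0$.

\textbf{Step 1. One scale.} Let $\eta=h_j\ge N^{-1+\eps}$. We claim that w.o.p.\ on the event $\Xi\cap\{v\le\Lambda\text{ on }\im z\ge\eta\}$,
\begin{equation}\label{eq:step}
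|v(z)-v(z')|\le C_1\big(\Lambda\eta^{\alpha/12}+N^{-3\eps/4}\big)\quad\text{if }\im z,\im z'\ge\eta/2,\ |z-z'|\le2\eta .
\end{equation}
On this event $v\le2\Lambda$ on $\{\im z\ge\eta/2\}$, by monotonicity. Apply Lemma~\ref{lem:complete} with $t=\eta^{1-\alpha/4}/\Lambda$.

Conditionally on $\mathcal F_1$, apply Lemma~\ref{lem:perturb} to $X_1$ with parameters $\eta/2$, $2\Lambda$ and $\eps/4$. Since $(1-\alpha/4)(1+\alpha)\ge1+\alpha/2$, we have
\[
\delta\le C\eta^{\alpha/3},\qquad \cE\le C\big(\Lambda\eta^{\alpha/3}+N^{-3\eps/4}\big).
\]
So the hypothesis of that lemma holds when $h_0$ is small.

By \eqref{eq:complete} and Lemma~\ref{lem:path}, $\|V\|\le2N$ w.o.p.\ on our event. Conditionally on $V$, apply Lemma~\ref{lem:char} with exponent $\eps/4$ to the right side of \eqref{eq:complete}. The two lemmas together give
\begin{equation}\label{eq:compare}
|v(z)-v_{V,\kappa t}(z)|\le C\big(\Lambda\eta^{\alpha/3}+N^{-3\eps/4}\big),\qquad\im z\ge\eta/2 .
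\end{equation}
For small $h_0$ it follows that $v_{V,\kappa t}\le3\Lambda$ on this half-plane, and also $3\kappa t\Lambda\ge\eta$. Lemma~\ref{lem:free} therefore applies with parameters $\kappa t$ and $3\Lambda$. It shows that $v_{V,\kappa t}$ varies by at most $C\Lambda\eta^{\alpha/12}$ over a distance $2\eta$. This proves \eqref{eq:step}, which is a statement about $X_1$ alone.

\textbf{Step 2. Induction on the scale.} Fix $h_0$ so small that also $C_1\sum_jh_j^{\alpha/12}\le1/4$. Trivially $v\le1/h_0=\Lambda/2$ on $\{\im z\ge h_0\}$. There are $O(\log N)$ scales $h_j\ge N^{-1+\eps}$. By \eqref{eq:step} and induction on $j$, w.o.p.\ on $\Xi$ we have, for each of these scales,
\[
\sup_{\im z\ge h_{j+1}}v(z)\le\frac\Lambda2+C_1\sum_{k\le j}\big(\Lambda h_k^{\alpha/12}+N^{-3\eps/4}\big)\le\Lambda .
\]
Hence $v$ is bounded and \eqref{eq:step} holds on all the scales.

For $r>h_0$ the second bound in (i) is now trivial. For $r\le h_0$, let $h_k$ be the smallest scale that is at least $r$. Move $z$ and $z'$ up to height $h_k$, one scale at a time, and compare the resulting points by \eqref{eq:step}. Summing the errors proves (i).

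\textbf{Step 3. Proof of (ii).} By (i) and \eqref{eq:compare} there is a constant $h_*>0$, depending on $\varrho$, with the following property. If $2N^{-1+\eps}\le\eta=h_j\le h_*$, then $v_{V,\kappa t}\ge\varrho/4$ on the segment $[\ii\eta/2,\ii\eta]$.

On this segment the function $\zeta(z)=z+\kappa t\,m_{V,\kappa t}(z)$ satisfies $\im\zeta\ge\kappa t\varrho/4$, and $|\zeta'|\le C_\varrho$ by \eqref{eq:free}. Also $|\nabla\log w_V(\zeta)|\le1/\im\zeta$ by \eqref{eq:ward}. So $\log w_V(\zeta(z))$ varies by at most $C_\varrho\eta^{\alpha/4}$ on the segment. Applying \eqref{eq:perturbw} and \eqref{eq:charw} at both endpoints, we get
\[
|\log w(\ii\eta/2)-\log w(\ii\eta)|\le C_\varrho\big(\eta^{\alpha/4}+N^{-\eps/4}\big).
\]
The sum over the scales is bounded. Since $w(\ii\eta)\le1/\eta$ and $\eta w(\ii\eta)$ is nondecreasing, (ii) follows.
\end{proof}

For universality we use the following case of \citet[Theorem~2.2]{LSY}, valid for both symmetry classes. In their notation $g=N^{-1+\eps}$ and $G=N^{-1/4}$. They take $V$ diagonal, which is no restriction because the law of $Z$ is invariant under conjugation.

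\begin{theorem}[Landon, Sosoe and Yau]\label{thm:LSY}
Fix $\eps\in(0,1/10]$ and $c,C>0$, and let $t'=N^{-1+2\eps}$. Call $V\in\cH_N$ \emph{regular} if $\|V\|\le N^2$ and
\[
c\le v_V(E+\ii\eta)\le C\qquad\text{for }|E|\le N^{-1/4},\quad N^{-1+\eps}\le\eta\le10 .
\]
Take any sequence of deterministic regular matrices $V$, and let $\rho'=\pi^{-1}v_{V,t'}(\ii0)$. Then the correlation functions of the eigenvalues of $N\rho'(V+\sqrt{t'}Z)$ converge vaguely to those of $\Sine_\beta$.
\end{theorem}

Write $\Theta_Y(f)=\Tr f(NY)$. The process $\Sine_\beta$ is determined by its correlation functions, and the sequence in the theorem is arbitrary. So for nonnegative $f\in C_c^\infty(\bR)$,
\begin{equation}\label{eq:LSY}
\bE\exp\big(-\Theta_{V+\sqrt{t'}Z}(f)\big)-\cL(f,\rho')\longrightarrow0,
\end{equation}
uniformly over regular $V$ with $\rho'$ in a compact subset of $(0,\infty)$.

\begin{proposition}\label{prop:univ}
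Let $\bar\rho=\pi^{-1}v(\ii\eta_N)$. For nonnegative $f\in C_c^\infty(\bR)$ and $\psi\in C_c((0,\infty))$,
\[
\limsup_{N\to\infty}\Big|\bE\Big[\psi(\bar\rho)\big(e^{-\Theta_{X_1}(f)}-\cL(f,\bar\rho)\big)\Big]\Big|\le2\|\psi\|_\infty\limsup_{N\to\infty}\bP(\Xi^c).
\]
\end{proposition}

\begin{proof}
Put
\[
\eps=\alpha/100,\qquad g=N^{-1+\eps},\qquad t'=N^{-1+2\eps},\qquad t=N^{-1+3\eps},\qquad s=\kappa t-t' .
\]
Apply Lemma~\ref{lem:complete}, and split $\sqrt{\kappa t}\,Z=\sqrt s\,Z'+\sqrt{t'}Z''$, where $Z',Z''$ are standard and $V,Z',Z''$ are independent. Let $V'=V+\sqrt s\,Z'$ and $Y=V'+\sqrt{t'}Z''$. On $\Xi$ we have $Y=X_1+W+R$. The estimates in Steps~1 and~2 hold w.o.p.\ on $\Xi$, with deterministic error bounds.

\textbf{Step 1. The matrices $X_1$ and $Y$ have the same local statistics.} By Proposition~\ref{prop:local} and monotonicity, $v\le CN^{5\eps}$ on $\{\im z\ge N^{-1-4\eps}\}$. Apply Lemma~\ref{lem:perturb} at this height. We have $\tau\le2KN^{-1-94\eps}$, so $\delta\le N^{-84\eps}$ and $\cE\le N^{-2\eps}$. Hence
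\begin{equation}\label{eq:micro}
|v_Y(z)-v(z)|\le N^{-\eps},\qquad\im z\ge N^{-1-4\eps}.
\end{equation}
Let $P_y$ be the Poisson kernel at height $y=N^{-4\eps}$. For any $A\in\cH_N$,
\[
\Theta_A(f*P_y)=\frac1\pi\int f(x)\,v_A\Big(\frac{x+\ii y}N\Big)dx .
\]
Moreover $|f*P_y-f|(x)\le C\sqrt y/(1+x^2)$, so that $|\Theta_A(f*P_y)-\Theta_A(f)|\le C\sqrt y\,v_A(\ii/N)$. For $A=X_1$ and $A=Y$ we have $v_A(\ii/N)\le CN^\eps$. Therefore
\begin{equation}\label{eq:theta}
|\Theta_{X_1}(f)-\Theta_Y(f)|\le CN^{-\eps}.
\end{equation}

\textbf{Step 2. The matrix $V'$ inherits the local law.} The following estimates are uniform on $\{\im z\ge g\}$. By Lemma~\ref{lem:char} with exponent $\eps/2$ and by \eqref{eq:micro}, $v_{V,\kappa t}=v+o(1)\le C$. Thus Lemma~\ref{lem:free} applies at time $\kappa t$, and $|m_{V,\kappa t}|\le C\log N$ by \eqref{eq:log}. The defining equation gives
\[
m_{V,\kappa t}(z)=m_{V,s}\big(z+t'm_{V,\kappa t}(z)\big).
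\]
So \eqref{eq:free} yields $|v_{V,\kappa t}-v_{V,s}|\le C(t'\log N/t)^{1/3}=o(1)$. By Lemma~\ref{lem:char} again,
\begin{equation}\label{eq:Vprime}
v_{V'}(z)=v_{V,s}(z)+o(1)=v(z)+o(1),\qquad\im z\ge g .
\end{equation}

Now apply Lemma~\ref{lem:char} conditionally on $V'$. It gives $v_{V',t'}=v+o(1)\le C$ on the same half-plane. Put $\rho'=\pi^{-1}v_{V',t'}(\ii0)$. Lemma~\ref{lem:free} and Proposition~\ref{prop:local} give
\begin{equation}\label{eq:rho}
\pi\rho'=v_{V',t'}(\ii g)+O\big((g/t')^{1/3}\big)=v(\ii g)+o(1)=\pi\bar\rho+o(1).
\end{equation}

\textbf{Step 3. Conclusion.} Let $\psi$ be supported in $[\varrho,\infty)$, and suppose that $\psi(\bar\rho)\ne0$ or $\psi(\rho')\ne0$. By \eqref{eq:rho} and Proposition~\ref{prop:local}, $v(E+\ii\eta)\ge\varrho$ for $|E|\le N^{-1/4}$ and $g\le\eta\le h_*$, where $h_*>0$ is a constant. By monotonicity, $v(E+\ii\eta)\ge\varrho h_*/10$ for $h_*\le\eta\le10$. So \eqref{eq:Vprime} shows that $V'$ is regular, with fixed constants.

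Together with \eqref{eq:theta} and \eqref{eq:rho}, this shows that the expectation in the proposition differs from
\[
\bE\Big[\mathbf 1_{\{V'\text{ regular}\}}\,\psi(\rho')\big(e^{-\Theta_Y(f)}-\cL(f,\rho')\big)\Big]
\]
by at most $2\|\psi\|_\infty\bP(\Xi^c)+o(1)$. Since $Z''$ is independent of $V'$, the last expectation tends to zero by \eqref{eq:LSY}.
\end{proof}

\section{From local to uniform ellipticity}\label{sec:general}

We use the theorem of \citet{Ost}. If $Y\in\cH_N$ and $S$ is invertible, then the $i$th eigenvalue of $S^*YS$ is $\theta_i$ times the $i$th eigenvalue of $Y$, where $\theta_i$ lies between the extreme eigenvalues of $S^*S$.

\begin{proof}[Proof of Theorems~\ref{thm:local} and~\ref{thm:univ}]
Fix $K$ and put $\alpha'=\min(\alpha,1/3)$. The estimates below hold w.o.p.\ on $\Omega_N(K)$.

\textbf{Step 1. A uniformly elliptic process.} Let $E\in J$ and $1/N\le\ell\le\ell_0$, where $\ell_0\le\min(1,T)$ is a small constant. Let $\Gamma$ be as in Lemma~\ref{lem:path}, real if $\beta=1$ and complex if $\beta=2$. We take it independent of the original filtration and enlarge the filtration by it. For $s\in[T-\ell,T]$ put
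\[
Y_s=X_s-E,\qquad S_s=I+\Gamma_s-\Gamma_{T-\ell},\qquad \widetilde X_s=S_s^*Y_sS_s .
\]
By It\^o's formula, $\widetilde X$ has the form \eqref{eq:ito} with
\[
\widetilde D=S^*DS+(\tr Y)I,\qquad (A,\widetilde aA)=\big(SAS^*,a(SAS^*)\big)+2\|YSA\|_2^2 .
\]
By (A), (B) and Lemma~\ref{lem:path}, we have $\|S_s-I\|\le C\ell^{1/3}$, and $\widetilde D,\widetilde a$ are $\alpha'$-H\"older with a constant independent of $E$ and $\ell$.

Since $\|(X_T-E_0)A\|_2^2\le2\|Y_TA\|_2^2+(2K)^{-1}\|A\|_2^2$, condition (C) gives
\[
(A,\widetilde a_sA)\ge(A,a_TA)+2\|Y_TA\|_2^2-C\ell^{\alpha'}\|A\|_2^2\ge(4K)^{-1}\|A\|_2^2
\]
if $\ell_0$ is small.

The process $\widehat X_s=\ell^{-1/2}\widetilde X_{T-\ell+\ell s}$, $s\in[0,1]$, has covariance $\widetilde a$ and drift $\ell^{1/2}\widetilde D$, evaluated at time $T-\ell+\ell s$. Hence the event $\Xi$ of Section~\ref{sec:elliptic} occurs for $\widehat X$, with exponent $\alpha'$ and with constants independent of $E$ and $\ell$.

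By Ostrowski's theorem the eigenvalues of $\widetilde X_T$ are
\begin{equation}\label{eq:ost}
\theta_i(\lambda_i-E),\qquad|\theta_i-1|\le C\ell^{1/3}.
\end{equation}
In the cone $\mathcal C=\{z\in\bC_+:|\re z|\le\im z\}$ we have $|x|\le2|x-z|$ for all real $x$. Therefore
\begin{equation}\label{eq:cone}
v_{X_T}(E+z)=\big(1+O(\ell^{1/3})\big)\,\ell^{-1/2}v_{\widehat X_1}(\ell^{-1/2}z),\qquad z\in\mathcal C .
\end{equation}

\textbf{Step 2. The local law.} Apply Proposition~\ref{prop:local} for all $E$ in a grid of $J$ of mesh $1/N$ and all $\ell=2^{-k}\ell_0\ge1/N$. With $\ell=\ell_0$, \eqref{eq:cone} gives the first bound in \eqref{eq:local}. For $z,z'\in\mathcal C$ with imaginary parts in $[N^{-1+\eps},r]$, it then gives, for each $\ell$,
\[
|v_{X_T}(E+z)-v_{X_T}(E+z')|\le C\ell^{1/3}+C\ell^{-1}\big(r^{\alpha'/12}+N^{-\eps/2}\big).
\]
Choose $\ell$ of the order of $\min\{\ell_0,(r^{\alpha'/12}+N^{-\eps/2})^{3/4}\}$. The right side is then at most $C(r^\gamma+N^{-\eps/8})$.

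Now let $E,E',\eta,\eta'$ be as in \eqref{eq:local}, and take $r=|E-E'|+\eta+\eta'$. The cone at the grid point nearest to $E$ contains $E+\ii\eta$, and the cone at the grid point nearest to $E'$ contains $E'+\ii\eta'$. Both contain $E+\ii r$. This proves Theorem~\ref{thm:local}(i).

\textbf{Step 3. Eigenvectors.} If $\beta=1$, we may assume that $q$ is real by treating its real and imaginary parts separately. Take $\ell=\ell_0$, $S=S_T$ and $\eta=N^{-1+\eps/2}$. Let $\lambda_i$ be as in (ii), and let $E$ be the nearest grid point.

By \eqref{eq:cone}, Proposition~\ref{prop:local}(ii) applies to $\widehat X$, with $\eps/2$ in place of $\eps$ and $\eta_N=(\ell N)^{-1/2}$. It gives $w_{\widetilde X_T}(\ii\eta)\le C_\varrho$. Since $\widetilde X_T^2+\eta^2\le2S^*(Y_T^2+\eta^2)S$, the vector $p=(S^*)^{-1}q$ satisfies
\[
\eta\,p^*(Y_T^2+\eta^2)^{-1}p\le2C_\varrho,\qquad\text{and hence}\qquad|p^*u_i|^2\le4C_\varrho\eta .
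\]
Let $O=2qq^*-I$. Replacing $\Gamma$ by $O\Gamma O$ preserves its law and replaces $p$ by $Op$. So the same bound holds for $Op$. Finally $p+Op=2(q^*p)q$ and $|q^*p|\ge1/2$. Thus $|q^*u_i|^2\le16C_\varrho\eta\le N^{-1+\eps}$, which is Theorem~\ref{thm:local}(ii).

\textbf{Step 4. Universality.} We may assume $\psi\ge0$. Take $E=E_0$ and a fixed $\ell\le\ell_0$. Put $\widetilde\rho=\pi^{-1}v_{\widetilde X_T}(\ii N^{-1/2})$ and $p_K=\limsup_N\bP(\Omega_N(K)^c)$. Apply Proposition~\ref{prop:univ} to $\widehat X$ with $\eta_N=(\ell N)^{-1/2}$, and undo the scaling. For nonnegative $h\in C_c^\infty(\bR)$ we obtain
\begin{equation}\label{eq:tilde}
\limsup_{N\to\infty}\Big|\bE\Big[\psi(\widetilde\rho)\big(e^{-\Theta_{\widetilde X_T}(h)}-\cL(h,\widetilde\rho)\big)\Big]\Big|\le2\|\psi\|_\infty\,p_K .
\end{equation}
By \eqref{eq:cone} and Step~2, $|\widetilde\rho-\rho_N(E_0)|\le C\ell^{1/3}$.

Choose nonnegative $f_\pm\in C_c^\infty(\bR)$ such that $f_-(\theta x)\le f(x)\le f_+(\theta x)$ whenever $|\theta-1|\le C\ell^{1/3}$. This can be done so that $f_\pm\to f$ in $L^1$ as $\ell\to0$. By \eqref{eq:ost},
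\[
\Theta_{\widetilde X_T}(f_-)\le\sum_if(N(\lambda_i-E_0))\le\Theta_{\widetilde X_T}(f_+).
\]
Also $|\cL(f_\pm,\varrho)-\cL(f,\varrho)|\le\varrho\|f_\pm-f\|_{L^1}$, and $\cL(f,\cdot)$ is continuous.

Use \eqref{eq:tilde} with $h=f_\pm$ and let $\ell\to0$. This shows that the upper limit of the modulus of the expectation in \eqref{eq:univ} is at most $4\|\psi\|_\infty p_K$. By \eqref{eq:tight}, $p_K\to0$ as $K\to\infty$, and Theorem~\ref{thm:univ} follows.
\end{proof}

\section{Discussion on conditions (B) and (C)}\label{sec:disc}

Condition (B) cannot be removed, even for uniformly elliptic processes. In \eqref{eq:particle} take $H_N=1/N$, $\sigma_N^2=1/N$ and $b_N(x)=-x/2$, and start from the eigenvalues of the GUE. This is the stationary Dyson dynamics of the GUE, and its particles do not collide. Lift it to \emph{real symmetric} matrices as in \eqref{eq:lift}. Then $D_t=-X_t/2$ and $1/2\le a_t\le1$, so (A) and (C) hold with probability as close to one as we wish. Yet the local limit is $\Sine_2$ rather than $\Sine_1$. The covariance here follows the eigenbasis, whose rotation becomes faster as $N$ grows.

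Condition (C) cannot be removed either. The direct sum of two independent matrix Brownian motions of size $N/2$ has constant coefficients. Its local limit is a superposition of two independent sine processes.

The exponent $\gamma$ and the error $N^{-\eps/8}$ in \eqref{eq:local} have not been optimized. We prove nothing about fluctuations at the spectral edge. There relaxation takes a time $t$ of order $N^{-1/3}$, and for $\alpha<1$ the error $t^{1+\alpha}$ in Lemma~\ref{lem:complete} exceeds the eigenvalue spacing $N^{-2/3}$.

\end{document}
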